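\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[height=23cm,width=16.5cm,hmarginratio={1:1}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathfrak B}
\newcommand{\bt}{\mathbf t}
\newcommand{\bG}{\mathbf G}
\newcommand{\jt}{\langle\mathbf t\rangle}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[On bounded solutions of the KdV hierarchy]{On bounded solutions of the KdV hierarchy:\\ global existence and polynomial stability}
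\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every real function on the line with bounded derivatives of all orders is the initial value of a unique global solution of the KdV hierarchy, and this solution grows more slowly than any power of time. Our main result is that no such solution is exponentially sensitive to its data. The effect of a localized perturbation after time $t$ is $O(t^{1+\delta})$ for every $\delta>0$, uniformly on bounded sets of data, and the exponent $1$ is optimal. No decay, periodicity, smallness or spectral condition is assumed. The proofs rest on a formula for the ratio of the tau-functions of two solutions in terms of their pairs of wave functions. We give applications to almost periodic data, to the small dispersion limit and to non-integrable perturbations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
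We use the normalizations of Dubrovin, Yang and Zagier \cite{DYZ}, and we include the definitions needed to read the results independently of that paper. Readers who know the KdV hierarchy may go straight to Theorems \ref{thm1}--\ref{thm3}.

\subsection{The KdV hierarchy with bounded initial data}
Let $\A$ be the ring of polynomials in $u,u_x,u_{xx},\dots$. The equation
\begin{equation}\label{beq}
b\,b_{xx}-\tfrac12\,b_x^2-2(\lambda-2u)\,b^2=-2\lambda
\end{equation}
has exactly one solution $b=1+\sum_{k\ge0}b_k\lambda^{-k-1}$ with $b_k\in\A$. It is the upper right entry of the basic matrix resolvent of \cite{BDY,DYZ}. The KdV hierarchy is the system
\begin{equation}\label{kdv}
\frac{\p u}{\p t_k}=\frac{\p_x b_k}{(2k+1)!!}\qquad(k\ge0).
\end{equation}
Here $t_0=x$, and the case $k=1$ is the KdV equation $u_t=uu_x+\frac1{12}u_{xxx}$. Write $\p_k=\p/\p t_k$. There are elements $\Omega_{k,l}\in\A$, with $\Omega_{0,k}=b_k/(2k+1)!!$, such that each solution has a tau-function $\tau$ satisfying $\p_k\p_l\log\tau=\Omega_{k,l}$.

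In \cite{DYZ} the whole Taylor series of $\log\tau$ is computed from a pair of wave functions, for \emph{arbitrary} initial data $f$. That theory is formal in $t_1,t_2,\dots$. It leaves open whether there is an actual solution behind the series, and how that solution depends on $f$. For rapidly decreasing and for periodic data, inverse spectral theory answers both questions \cite{Mar,MT,KP}. We answer them for data that are only assumed to be smooth and bounded.

Let $C_b^\infty$ be the space of real functions on $\RR$ whose derivatives of all orders $j\ge0$ are bounded. A set $\B\subset C_b^\infty$ is \emph{bounded} if $\sup_{f\in\B}\|f^{(j)}\|_\infty<\infty$ for each $j$. Fix any $m\ge1$, and put $\bt=(t_1,\dots,t_m)$ and $\jt=1+|\bt|$. A \emph{bounded solution} is a smooth real function $u(x,\bt)$ on $\RR\times\RR^m$ that satisfies \eqref{kdv} for $k\le m$ and has each derivative bounded when $\bt$ stays in a compact set. Its initial value is $f=u(\cdot,\mathbf 0)$. Three families of data should be kept in mind.

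\begin{example}\label{ex1}
Smooth almost periodic functions of any size, for instance $f(x)=\cos x+\cos\sqrt2x$.
\end{example}

\begin{example}\label{ex2}
The functions $f(\varepsilon x)$, with $f\in C_b^\infty$ fixed and $0<\varepsilon\le1$. They form a bounded set, and they govern the small dispersion limit.
\end{example}

\begin{example}\label{ex3}
Sums $\sum_{n\in\ZZ}\kappa_n^2\operatorname{sech}^2\kappa_n(x-x_n)$, with the $\kappa_n$ in a compact subset of $(0,\infty)$ and $x_{n+1}-x_n\ge1$. Such data model the soliton gases of integrable turbulence \cite{Zak}.
\end{example}

\begin{theorem}\label{thm1}
Every $f\in C_b^\infty$ is the initial value of exactly one bounded solution $u$. For each bounded set $\B$, each $j\ge0$ and each $\delta>0$ there is a constant $C$ such that
\begin{equation}\label{growth}
|\p_x^ju(x,\bt)|\le C\,\jt^{\delta}\qquad(f\in\B,\ x\in\RR,\ \bt\in\RR^m).
\end{equation}
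\end{theorem}

The closest earlier result is due to Kotani \cite{Kot}. He constructed a global KdV flow on a class of potentials that is defined through the high energy behaviour of the Weyl functions and contains all smooth almost periodic functions. For such data the existence of a global solution is therefore his. Chapouto, Killip and Vi\c san \cite{CKV} proved that bounded solutions of the KdV equation are unique. Tsugawa \cite{Tsu} obtained local solutions for quasi-periodic data, and Damanik and Goldstein \cite{DG} obtained global ones for small analytic data with Diophantine frequencies. Reflectionless almost periodic data with suitable spectra are treated in \cite{Ego,BDGL,EVY}, and white noise in \cite{KMV}. We are not aware of an earlier bound like \eqref{growth}, even for general quasi-periodic data.

\subsection{Dependence on the initial data}
Gronwall's inequality allows two solutions to separate exponentially in time. Integrability is expected to prevent this. For decreasing or periodic data one sees it in action-angle variables, but the resulting constants depend on fine spectral data, such as the spacing of eigenvalues and the size of norming constants. They give no uniform control as the support or the period grows. For a general bounded potential no such variables are available. The main theorem of this paper says that the expectation is nevertheless correct, uniformly.

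\begin{theorem}\label{thm2}
Let $\B$ be a bounded set, and let $j,N\ge0$ and $\delta>0$. There are $C$ and $M$ such that the solutions $u,\wt u$ with any initial values $f,\wt f\in\B$ satisfy
\begin{equation}\label{main}
\bigl|\p_x^j(\wt u-u)(x,\bt)\bigr|\le C\,\jt^{1+\delta}\int_\RR\Bigl(1+\frac{|x-y|}{\jt^{1+\delta}}\Bigr)^{-N}\sum_{i\le M}\bigl|\p_y^i(\wt f-f)(y)\bigr|\,dy
\end{equation}
for all $x$ and $\bt$. In particular, after renaming $\delta$,
\begin{equation}\label{sup}
\bigl\|\p_x^j(\wt u-u)(\cdot,\bt)\bigr\|_\infty\le C\,\jt^{2+\delta}\,\|\wt f-f\|_{C^M}.
\end{equation}
\end{theorem}

Thus the hierarchy is globally well-posed in $C_b^\infty$, and its Lipschitz constants grow polynomially, with an exponent that is the same for all flows and all derivatives. The exponent $1$ in the prefactor of \eqref{main} cannot be lowered. Indeed, the derivative in $\kappa$ of the soliton $\kappa^2\operatorname{sech}^2\kappa(x+\kappa^2t/3)$ is localized at $t=0$ and grows linearly in $t$.

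\subsection{From wave functions to the variation of the tau-function}
Let $u$ be a bounded solution and $L=\p_x^2+2u$. Let $B_k$ be the polynomial part in $\lambda$ of $\lambda^kb/(2k+1)!!$. The hierarchy makes the Lax system
\begin{equation}\label{lax}
L\psi=\lambda\psi,\qquad \p_k\psi=B_k\,\psi_x-\tfrac12(\p_xB_k)\,\psi\qquad(0\le k\le m)
\end{equation}
compatible. For $\lambda$ outside the spectrum of $L$, this system has solutions $\psi_\pm$ that are square integrable near $x=\pm\infty$. They are the analytic counterpart of the formal pair of wave functions of \cite{DYZ}. With $p=(x,\bt)$, put
\begin{equation}\label{defG}
G(p,y;\lambda)=\frac{\psi_+(p)\,\psi_-(y,\mathbf 0)}{W},\qquad W=\psi_+\,\p_x\psi_--\psi_-\,\p_x\psi_+ .
\end{equation}
This function does not depend on how $\psi_\pm$ are normalized. For $\ell,\Lambda\ge1$ let $\Gamma$ be the positively oriented boundary of the region
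\begin{equation}\label{Gamma}
\re\lambda\le\Lambda,\qquad|\im\lambda|\le\ell^{-1}\max(\Lambda,|\re\lambda|)^{-m-1}.
\end{equation}

\begin{theorem}\label{thm3}
Let $u,\wt u$ be bounded solutions whose initial values differ by a compactly supported function $w=\wt f-f$. Normalize $\p_x\log(\wt\tau/\tau)$ to vanish on the initial line to the right of the support of $w$. Given $p$, take $\ell$ and then $\Lambda$ sufficiently large. Then
\begin{equation}\label{formula}
\p_x\log\frac{\wt\tau}{\tau}\,(p)=-\frac1{\pi i}\int_\Gamma\Bigl(\int_\RR w(y)\,G(p,y;\lambda)\,\wt G(p,y;\lambda)\,dy\Bigr)d\lambda .
\end{equation}
The integral over $\Gamma$ converges absolutely and may be differentiated in $x$. Its first derivative gives $\wt u-u$.
\end{theorem}

Expansions in products of eigenfunctions go back to Borg \cite{Borg}, and Sachs \cite{Sachs} used squared eigenfunctions to solve the KdV equation linearized about a decreasing solution. Formula \eqref{formula} is a version for arbitrary bounded solutions. Contours that approach the spectrum at a polynomial rate appear in \cite{Kot}, and the diagonal Green's function is the main tool of \cite{KV,KMV,CKV}.

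The difficulty in passing from \eqref{formula} to \eqref{main} is that $G$ can be exponentially large in $\bt$ on every admissible contour. We overcome it by comparing $G$ with the function obtained by exchanging $\psi_+$ and $\psi_-$. The product of these two functions is of polynomial size, and their difference is entire. Carleman's method then shows that on each disc of radius about $1/|\bt|$ centred on the spectrum, one of the two is of polynomial size. The large part of the integrand is therefore locally entire, and it can be removed by Cauchy's theorem.

\subsection{Applications}
The first application gives an analytic meaning to the series of \cite{DYZ}.

\begin{cor}\label{cor1}
For $f\in C_b^\infty$ the tau-function is a smooth positive function on all of $\RR^{m+1}$. Up to a linear term, the Taylor series of its logarithm at $\bt=\mathbf 0$ is the formal series determined in \cite[Theorem 1]{DYZ}.
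\end{cor}

\noindent{\bf Example \ref{ex1}: almost periodic data.} Deift \cite{Dei} asked about the evolution of general almost periodic data. For rough data, even almost periodicity in $x$ can be lost \cite{CKV}. For smooth data this never happens.

\begin{cor}\label{cor2}
If $f\in C_b^\infty$ is almost periodic, then for every $\bt$ the function $u(\cdot,\bt)$ is almost periodic and has the same frequency module. If $f(x)=F(\alpha x)$ with $F\in C^\infty(\mathbb T^\nu)$ and $\alpha\in\RR^\nu$ arbitrary, then $u(x,\bt)=U(\alpha x,\bt)$ with $U(\cdot,\bt)$ Lipschitz on $\mathbb T^\nu$.
\end{cor}

\noindent{\bf Example \ref{ex2}: small dispersion.} After wave breaking the solution oscillates on the scale $\varepsilon$, and the energy method gives a stability constant $e^{Ct/\varepsilon}$. The true constant is polynomial.

\begin{cor}\label{cor3}
Let $v,\wt v$ be the bounded solutions of $v_t=vv_x+\frac{\varepsilon^2}{12}v_{xxx}$ with initial values $f,\wt f\in\B$. Then for all $t$ and all $0<\varepsilon\le1$,
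\[
\|(\wt v-v)(\cdot,t)\|_\infty\le C\,(1+|t|/\varepsilon)^{2+\delta}\,\|\wt f-f\|_{C^M},
\]
where $C$ and $M$ depend only on $\B$ and $\delta$.
\end{cor}

\noindent{\bf Example \ref{ex3}: soliton gases.} By \eqref{sup}, nearby gases separate at most polynomially in time. The same estimate controls non-integrable perturbations of any bounded solution.

\begin{cor}\label{cor4}
Let $v\in C^1([0,t_*],C_b^\infty)$ take values in $\B$, and put $F=v_t-vv_x-\frac1{12}v_{xxx}$. Let $u$ be the KdV solution with the same initial value. Then for $0\le t\le t_*$,
\[
\|\p_x^j(v-u)(\cdot,t)\|_\infty\le C\,(1+t)^{2+\delta}\int_0^t\|F(\cdot,s)\|_{C^M}\,ds ,
\]
where $C$ and $M$ depend only on $\B$, $j$ and $\delta$.
\end{cor}

So if $F$ has size $\varepsilon$, and as long as $v$ stays in $\B$, it follows the KdV solution up to times $\varepsilon^{-1/3+\delta}$. Gronwall's inequality gives only times of order $\log(1/\varepsilon)$.

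\subsection*{Organization of the paper}
Section \ref{s2} collects facts about wave functions. Theorem \ref{thm3} is proved in Section \ref{s3}, Theorem \ref{thm1} in Section \ref{s4}, and Theorem \ref{thm2} in Section \ref{s5}. Section \ref{s6} contains the proofs of the corollaries and further remarks.

\section{Review of wave functions and the matrix resolvent}\label{s2}

\subsection{Weyl solutions and the Weyl matrix}
Give $\p_x^iu$ the weight $1+i/2$ and $\lambda$ the weight $1$. Then $b_k$ is homogeneous of weight $k+1$. It is the sum of $4^{-k}\p_x^{2k}u$ and of nonlinear terms involving derivatives of order at most $2k-2$. We write $z=\sqrt\lambda$ with $\re z\ge0$, and we use the Euclidean norm for vectors and matrices.

For $\vec\psi=(\psi,\psi_x)^t$ the system \eqref{lax} reads $\p_k\vec\psi=U_k\vec\psi$, where
\[
U_k=\begin{pmatrix}-\frac12\p_xB_k&B_k\\[2pt](\lambda-2u)B_k-\frac12\p_x^2B_k&\frac12\p_xB_k\end{pmatrix}.
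\]
Its transfer matrix $T(p,q)$ is defined by $\vec\psi(p)=T(p,q)\vec\psi(q)$. It is entire in $\lambda$, is real for real $\lambda$, and has determinant $1$. For fixed $\lambda$ and $\bt$, the matrix $T((x,\bt),(x,\mathbf 0))$ is bounded uniformly in $x$. Hence a solution of \eqref{lax} that is square integrable near $\pm\infty$ at $\bt=\mathbf 0$ remains so for every $\bt$. This gives the solutions $\psi_\pm$. Their Wronskian $W$ is constant.

The Weyl matrix at the point $p$ is
\[
\M_p(\lambda)=\frac{\vec\psi_+(p)\vec\psi_-(p)^t+\vec\psi_-(p)\vec\psi_+(p)^t}{2W}.
\]
Its upper left entry $g=\psi_+\psi_-/W$ is the diagonal of the kernel of $(\lambda-L)^{-1}$. By Weyl--Titchmarsh theory \cite[Chapter 9]{Tes}, there is a positive semidefinite matrix measure $\rho_p$, carried by the spectrum of $L$, such that
\begin{equation}\label{herg}
\M_p(\lambda)-\M_p(\lambda')=\int\Bigl(\frac1{\lambda-s}-\frac1{\lambda'-s}\Bigr)d\rho_p(s).
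\end{equation}
Put $J=\bigl(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\bigr)$ and $T=T(p,q)$, and define
\begin{equation}\label{Gpm}
\bG_\pm=\frac{\vec\psi_\pm(p)\,\vec\psi_\mp(q)^t}{W}=T\,\bigl(\M_q\pm\tfrac12J\bigr).
\end{equation}
For $q=(y,\mathbf 0)$ the first column of $\bG_+$ is $(G,\p_xG)^t$. The matrices $\bG_\pm$ have rank one, so
\begin{equation}\label{three}
\bG_+-\bG_-=TJ,\qquad|\bG_+|\,|\bG_-|=\bigl|\M_p+\tfrac12J\bigr|\,\bigl|\M_q+\tfrac12J\bigr|,\qquad\M_p=T\M_qT^t .
\end{equation}

\subsection{High energies}\label{s22}
To keep track of constants we make the following \emph{standing assumptions}. We fix $\gamma\ge1$ and constants $A_0,A_1,\dots$. The parameters $\ell,\Lambda$ and the bounded solution $u$ satisfy
\begin{equation}\label{H}
1\le\ell\le\Lambda^\gamma,\qquad|\p_x^ju(x,\bt)|\le A_j\Lambda^{1/2}\quad(j\ge0)
\end{equation}
for all $x\in\RR$ and all $\bt$ in a ball centred at the origin. The points $p,q$ have their times in this ball, and $|p-q|\le2\ell$. Integrals from $q$ to $p$ are taken along the segment.

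Constants in $\lesssim$ and $O(\cdot)$ may depend on $m$, $\gamma$, the $A_j$, and the orders $j,M,N$ occurring in the statement. We assume that $\Lambda$ exceeds a constant $\Lambda_0$ with the same dependence. In particular, the spectrum of $L$ lies in $(-\infty,\Lambda/2]$.

Let $\Gamma_0$ be the part of $\Gamma$ with $\re\lambda\ge-\Lambda$. We call the rest of $\Gamma$ the \emph{tails}. They lie in the set
\[
\mathcal R=\bigl\{\lambda:\ |\lambda|\ge\Lambda,\ \re z\ge|\lambda|^{-\gamma-m-2}\bigr\}.
\]
For an integer $K>m+1$ put
\[
\beta=1+\sum_{k<K}\frac{b_k}{\lambda^{k+1}},\qquad a_k=\frac{zB_k}\beta,\qquad\omega=\sum_{k=0}^ma_k\,dt_k,\qquad
S=\frac1{\sqrt\beta}\begin{pmatrix}\beta&\beta\\ \frac12\beta_x+z&\frac12\beta_x-z\end{pmatrix}.
\]
The next lemma is the usual WKB approximation, built from the truncated matrix resolvent.

\begin{lemma}\label{wkb}
Given $M$, the following statements hold if $K$ is large enough.

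{\rm(i)} For $|\lambda|\ge\Lambda$, the function $\beta-1$ and each of its $x$-derivatives are $O(|z|^{-1})$, and
\begin{equation}\label{rea}
\re a_0\ge\tfrac12\re z,\qquad|\re a_k|\lesssim|z|^{2k}\re z .
\end{equation}
The substitution $\vec\psi=S\xi$ turns \eqref{lax} into
\begin{equation}\label{diag}
\p_k\xi=\bigl(\operatorname{diag}(a_k,-a_k)+O(|\lambda|^{-M})\bigr)\,\xi .
\end{equation}

{\rm(ii)} For $\lambda\in\mathcal R$ the functions $\psi_\pm$ do not vanish, and
\[
\frac{\p_x\psi_\pm}{\psi_\pm}=\frac{\beta_x\mp2z}{2\beta}+O(|\lambda|^{-M}),\qquad
\frac{\psi_\pm(p)}{\psi_\pm(q)}=\sqrt{\frac{\beta(p)}{\beta(q)}}\;e^{\mp\int_q^p\omega}\,\bigl(1+O(|\lambda|^{-M})\bigr).
\]
In particular, $2zg=\beta+O(|\lambda|^{-M})$ and $\M_p=O(|z|)$.

{\rm(iii)} If $\lambda$ lies in the region \eqref{Gamma} and $\re\lambda\le-\Lambda$, then $|\re\int_q^p\omega|\lesssim1$ and $|T(p,q)|\lesssim|z|$.
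\end{lemma}

\begin{proof}
(i) An element of $\A$ of weight $\nu$ has degree at most $\nu$. By \eqref{H}, it and its $x$-derivatives are $O(|z|^\nu)$ for $|\lambda|\ge\Lambda/16$. This proves the bounds on $\beta$. It also shows that in this range $a_k$ is an odd holomorphic function of $z$ with real coefficients, and that $a_k=z^{2k+1}/(2k+1)!!+O(|z|^{2k})$.

If $\re z\ge|z|/2$, then \eqref{rea} follows at once. Otherwise $|\im z|\ge|z|/2$, and we integrate $da_k/dz$ along the horizontal segment from $i\im z$ to $z$. At the starting point $a_k$ is purely imaginary. On the segment, Cauchy's estimate gives $da_k/dz=O(|z|^{2k})$ and $da_0/dz=1+O(|z|^{-1})$. This proves \eqref{rea}.

Equation \eqref{beq} and the identity $\p_kb=B_kb_x-b\,\p_xB_k$ (see \cite[Section 2]{DYZ}) say that
\[
E_k=S^{-1}(U_kS-\p_kS)-\operatorname{diag}(a_k,-a_k)
\]
would vanish, as a formal series, if $\beta$ were replaced by $b$. Hence the entries of $\beta E_k$ are finite sums of terms $c\,z^{2k+1-2\nu}$, where $c\in\A$ has weight $\nu>K$. Each such term is $O(|z|^{2k+1-K})$. This proves \eqref{diag}.

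(ii) Put $M_1=M+\gamma+m+1$, and use (i) with the exponent $M_2=M_1+\gamma+m+3$. The ratio $r=\xi_1/\xi_2$ satisfies
\[
\p_xr=2a_0r+O(|\lambda|^{-M_2})(1+|r|^2).
\]
By \eqref{rea} and the definition of $\mathcal R$, the modulus $|r|$ increases with $x$ on the circle $|r|=|\lambda|^{-M_1}$. So the closed disc bounded by this circle is invariant as $x$ decreases. By compactness, some solution $r$ stays in the disc for all $x\in\RR$. For this solution $\re(\p_x\xi_2/\xi_2)\le-\frac14\re z$, so it corresponds to $\psi_+$.

This argument applies at every time. Therefore, at every point,
\[
\psi_+=\sqrt\beta\,\xi_2\,(1+r),\qquad|r|\le|\lambda|^{-M_1},\qquad\p_k\log\xi_2=-a_k+O(|\lambda|^{-M_2}).
\]
Since $\ell\le|\lambda|^\gamma$, both formulas for $\psi_+$ follow. The case of $\psi_-$ is symmetric.

(iii) Here $\re z\lesssim\ell^{-1}|\lambda|^{-m-1}$, so the first claim follows from \eqref{rea}. For the second, apply Gronwall's inequality to \eqref{diag} with $M\ge\gamma$, and use $|S|\lesssim|z|$ and $|S^{-1}|\lesssim1$.
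\end{proof}

\section{From two pairs of wave functions to the difference of two solutions}\label{s3}
In this section both $u$ and $\wt u$ satisfy the standing assumptions. The function $w=\wt f-f$ is supported in $[y_0,y_1]$, and $|p-(y,\mathbf 0)|\le\ell$ for all $y\in[y_0,y_1]$. In the situation of Theorem \ref{thm3} this can be arranged with $\gamma=1$, by taking $\ell$ and then $\Lambda$ large. Put
\[
q=(y_1,\mathbf 0),\qquad I(\lambda)=2\int w(y)\,G(p,y;\lambda)\,\wt G(p,y;\lambda)\,dy,\qquad\|w\|_{M,1}=\sum_{i\le M}\int|w^{(i)}|\,dy .
\]

\begin{lemma}\label{decay}
For $\lambda\in\mathcal R$ we have
\begin{equation}\label{Ibound}
|\p_x^jI(\lambda)|\lesssim\|w\|_{M,1}\,|z|^{j-M}\exp\Bigl(-\re\int_q^p(\omega+\wt\omega)\Bigr).
\end{equation}
On the tails of $\Gamma$ the exponential factor is bounded.
\end{lemma}

\begin{proof}
We write
\[
I=2\,g(q)\,\wt g(q)\;\frac{\psi_+\wt\psi_+(p)}{\psi_+\wt\psi_+(q)}\;\int w(y)\,\frac{\psi_-\wt\psi_-(y,\mathbf 0)}{\psi_-\wt\psi_-(q)}\,dy .
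\]
Only the middle factor depends on $x$. By $L\psi_+=\lambda\psi_+$ and Lemma \ref{wkb}(ii), its $j$th derivative is at most a constant times $|z|^j$ times the exponential in \eqref{Ibound}.

In the last integral we insert the approximation of Lemma \ref{wkb}(ii). By \eqref{rea}, the factor $\exp\bigl(-\int_y^{y_1}(a_0+\wt a_0)\bigr)$ has modulus at most $1$. So the error term contributes $O(|\lambda|^{-M})\|w\|_{0,1}$. In the main term we integrate by parts $M$ times. Each step gains a factor $|z|^{-1}$, because $a_0+\wt a_0=z(1/\beta+1/\wt\beta)$ and the derivatives of $\beta,\wt\beta$ are bounded. The last assertion is Lemma \ref{wkb}(iii).
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
On the initial line, normalize the wave functions by $\wt\psi_+=\psi_+$ for $x\ge y_1$ and $\wt\psi_-=\psi_-$ for $x\le y_0$. Write $[\phi,\psi]=\phi\psi_x-\phi_x\psi$. On that line $\p_x[\psi_-,\wt\psi_-]=-2w\psi_-\wt\psi_-$.

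Let $\phi$ be the solution of the Lax system of $\wt u$ with $\vec\phi(q)=\vec\psi_-(q)$. Taking Wronskians with $\wt\psi_\pm$ at $q$, we find
\[
\phi=\frac W{\wt W}\,\wt\psi_--\frac2{\wt W}\Bigl(\int w\,\psi_-\wt\psi_-\,dy\Bigr)\wt\psi_+ .
\]
The matrix $Y=\wt T(p,q)\,T(p,q)^{-1}$ is entire in $\lambda$. It maps the Cauchy data at $p$ of $\psi_+$ and $\psi_-$ to those of $\wt\psi_+$ and $\phi$. Hence $Y_{12}=(\phi\psi_+-\wt\psi_+\psi_-)(p)/W$. For $\lambda\in\mathcal R$ this can be written as
\begin{equation}\label{YI}
Y_{12}+I=\frac{\wt g(p)}{\chi}-g(p)\,\chi,\qquad\text{where}\quad\chi=\frac{\wt\psi_+(p)}{\psi_+(p)} .
\end{equation}

Now keep $p,\ell,\Lambda$ fixed and let $\lambda\to\infty$ in $\mathcal R$. From the definition of $B_k$,
\[
a_k=\frac{z^{2k+1}}{(2k+1)!!}-\frac{\Omega_{0,k}}z+O(z^{-3}).
\]
Since $\wt\psi_+(q)=\psi_+(q)$, Lemma \ref{wkb}(ii) gives $\chi=1+\Phi/z+O(z^{-2})$, where
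\[
\Phi=\int_q^p\sum_{k=0}^m(\wt\Omega_{0,k}-\Omega_{0,k})\,dt_k=\p_x\log\frac{\wt\tau}\tau\,(p).
\]
Also $2zg$ and $2z\wt g$ are $1+O(z^{-2})$. So \eqref{YI} yields
\begin{equation}\label{asym}
Y_{12}+I=-\Phi/\lambda+O(|\lambda|^{-3/2}).
\end{equation}

Let $\Gamma^R$ be the part of $\Gamma$ with $\re\lambda\ge-R$. The function $Y_{12}+I$ is holomorphic off $(-\infty,\Lambda/2]$. So we may deform $\Gamma^R$ into the circular arc centred at $0$ with the same endpoints. This arc lies in $\mathcal R$, and by \eqref{asym} the integral of $Y_{12}+I$ tends to $-2\pi i\,\Phi$ as $R\to\infty$.

For the entire function $Y_{12}$ we may instead replace $\Gamma^R$ by the vertical segment joining its endpoints. This segment has length $O(R^{-2})$, and $Y=O(R)$ on it by Lemma \ref{wkb}(iii). So the integral of $Y_{12}$ tends to $0$. We conclude that $\int_\Gamma I\,d\lambda=-2\pi i\,\Phi$, which is \eqref{formula}. Absolute convergence and differentiation under the integral sign are justified by Lemma \ref{decay}. \qed

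\subsection{Uniqueness and locality}
Taking $w=0$ in Theorem \ref{thm3} shows that \emph{a bounded solution is determined by its initial value}. The same formula shows that distant data have little influence.

\begin{prop}\label{local}
For all $j$ and $N$ there are $M$ and $C_0$ with the following property. If the distance from $x$ to $[y_0,y_1]$ is at least $C_0\jt\Lambda^m$, then
\[
|\p_x^j(\wt u-u)(p)|\lesssim\Lambda^{-N}\|w\|_{M,1}.
\]
\end{prop}

\begin{proof}
The hierarchy is invariant under $(x,\bt)\mapsto(-x,-\bt)$, so we may assume $x>y_1$. In \eqref{formula}, replace $\Gamma_0$ by the circular arc centred at $0$ with the same endpoints. This arc lies in $\mathcal R$, and on it \eqref{rea} gives
\[
\re\int_q^p(\omega+\wt\omega)\ge\bigl(x-y_1-C|\bt|\Lambda^m\bigr)\re z\ge0
\]
if $C_0$ is large. So by Lemma \ref{decay} we have $|\p_x^{j+1}I|\lesssim\|w\|_{M,1}|z|^{j+1-M}$ on the whole contour. It remains to take $M$ large and integrate.
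\end{proof}

\section{Global solutions}\label{s4}
We use one classical existence result: \emph{every real $f\in C_c^\infty(\RR)$ is the initial value of a bounded solution.} In fact the flows \eqref{kdv} are global on $H^\infty(\RR)$ and commute there; see \cite{Saut,KKL}, or \cite{Mar} for the inverse scattering construction.

\subsection{Compactly supported data}
We first show that such a solution depends very weakly on the length of the support. The tool is the trace formula of Craig \cite{Craig} and Gesztesy--Simon \cite{GS}, together with the bound for its density in terms of the reflection coefficient.

\begin{prop}\label{compact}
Let $\B$ be bounded, $j\ge0$ and $\delta>0$. If $f\in\B$ is supported in an interval of length $d\ge1$, then $|\p_x^ju|\le Cd^{\,\delta}$ on all of $\RR\times\RR^m$, with $C=C(\B,j,\delta)$.
\end{prop}

\begin{proof}
On the initial line take $\psi_+=e^{-zx}$ to the right of the support and $\psi_-=e^{zx}$ to its left. At every point $p$, the values $\psi_\pm(p)$ are then entire in $z$.

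Let $z\ne0$ be purely imaginary. The Lax system is then real, so there are constants $\alpha,c$ with $\psi_-=\alpha\,\overline{\psi_+}+c\,\psi_+$ at all points. Taking Wronskians gives $|\alpha|^2-|c|^2=1$ and $W=2z\alpha$. Thus
\begin{equation}\label{refl}
2zg=|\psi_+|^2\Bigl(1+\frac c\alpha\cdot\frac{\psi_+}{\overline{\psi_+}}\Bigr).
\end{equation}

We estimate $c$ from \eqref{diag} with $k=0$ on the initial line, where $\Lambda$ can be taken to be a constant depending on $\B$ and $M$. To the left of the support $\xi=(e^{zx},0)$, and to the right $\xi=(\alpha e^{zx},ce^{-zx})$. Since $a_0$ is purely imaginary, Gronwall's inequality gives $|c|\lesssim d\,|\lambda|^{-M}$ whenever $|\lambda|\ge\Lambda$ and $d\,|\lambda|^{-M}\le1$.

Fix $p$. For $\im\lambda>0$ we have $-\pi<\arg g<0$, so $\log(2zg)$ has bounded imaginary part there. Put $\zeta(s)=-\pi^{-1}\arg(2zg)(s+i0)$. Then $|\zeta|\le1$. By \eqref{refl}, $|\zeta(s)|\le\frac12|c/\alpha|$ for $s<0$.

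For $s>s_0=2\|f\|_\infty$ we have $W\neq0$, because $s$ is not an eigenvalue at time $\mathbf 0$. So $g$ is real analytic on $(s_0,\infty)$. It decreases to $0$ there, hence it is positive, and $\zeta=0$. Since $2zg\to1$ as $\lambda\to+\infty$, we obtain
\[
\log(2zg)=\int_{-\infty}^{s_0}\frac{\zeta(s)\,ds}{\lambda-s}.
\]
By Lemma \ref{wkb}(ii), the function $2zg$ has the asymptotic expansion $b$ as $\lambda\to+\infty$. Writing $\log b=\sum_{k\ge0}c_k\lambda^{-k-1}$, we get $c_k(p)=\int s^k\zeta(s)\,ds$.

Take $M>\max(k+1,1/\delta)$, and let $X=X_0d^{\,\delta}$ with $X_0$ a large constant. Then
\[
|c_k(p)|\lesssim X^{k+1}+d\int_X^\infty s^{k-M}\,ds\lesssim X^{k+1},
\]
uniformly in $p$. Now $c_k$ has weight $k+1$, and it is the sum of $4^{-k}\p_x^{2k}u$ and of terms involving derivatives of order at most $2k-2$. Induction on $k$, with Landau's inequality for the odd derivatives, gives $|\p_x^ju|\lesssim X^{1+j/2}$. Since $\delta$ is arbitrary, the proposition follows.
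\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Uniqueness was proved in Section \ref{s3}. Choose a smooth partition of unity $\chi_n(x)=\chi_0(x-n)$, $n\in\ZZ$, with $\chi_0$ supported in $[-1,1]$. For a finite set $X\subset\ZZ$, let $u_X$ be the solution with initial value $\sum_{n\in X}\chi_nf$. As $X$ and $f\in\B$ vary, these initial values form a bounded set. We claim that \eqref{growth} holds for $u_X$, uniformly in $X$.

Fix $p=(x,\bt)$ and put $D=D_0\jt^2$, with $D_0$ a large constant. Let $X_0$ be the set of $n\in X$ with $|n-x|\le D$. Proposition \ref{compact} gives $|\p_x^ju_{X_0}(p)|\lesssim D^\delta$.

Add the remaining $n\in X$ one at a time, in order of increasing $d=|n-x|$. At each step we compare two solutions whose initial values are supported in an interval of length $2d+2$ and differ by $\chi_nf$. By Proposition \ref{compact}, both satisfy the standing assumptions with
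\[
\Lambda=d^{1/(4m)},\qquad\ell=3d,\qquad\gamma=5m,
\]
and with constants $A_i$ that depend only on $\B$ and $m$. Since $\jt\le(d/D_0)^{1/2}$, we have $d-1\ge C_0\jt\Lambda^m$ if $D_0$ is large. Proposition \ref{local} with $N=8m$ then shows that the step changes $\p_x^ju(p)$ by $O(d^{-2})$. These changes have a bounded sum. So $|\p_x^ju_X(p)|\lesssim\jt^{2\delta}$, which proves the claim.

The equations \eqref{kdv} now bound the time derivatives as well. Take $X=\ZZ\cap[-n,n]$ and let $n\to\infty$. By the Arzel\`a--Ascoli theorem, a subsequence of the $u_X$ converges locally uniformly with all derivatives. The limit is a bounded solution with initial value $f$, and it satisfies \eqref{growth}. \qed

\begin{remark}\label{cont}
The same compactness argument, together with uniqueness, gives a continuity property. If the functions $f_n$ stay in a bounded set and converge locally uniformly to $f$, then their solutions converge to that of $f$ locally uniformly with all derivatives.
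\end{remark}

\section{The polynomial bound}\label{s5}

\subsection{A dichotomy for two holomorphic functions}
We need the Carleman--Tsuji inequality \cite[Theorem III.67]{Tsuji}, in the following form. Let $v\ge0$ be continuous and subharmonic near the closed unit disc. Let $\theta(r)$ be the angular measure of the part of the circle $|\lambda|=r$ on which $v>0$. Put $\alpha(r)=\pi/\theta(r)$, except that $\alpha(r)=0$ if $v>0$ on the whole circle. Then, with an absolute constant $C$,
\begin{equation}\label{tsuji}
\max_{|\lambda|\le r_0}v\le C\exp\Bigl(-\int_{2r_0}^{1/2}\alpha(r)\,\frac{dr}r\Bigr)\max_{|\lambda|\le1}v\qquad(0<r_0<\tfrac14).
\end{equation}
We apply it to two functions at once, as in the proof of the Denjoy--Carleman--Ahlfors theorem.

\begin{lemma}\label{dich}
Let $P\ge e^4$ and $\Theta>0$. Let $h_+,h_-$ be vector-valued functions, holomorphic near the closed unit disc, with $|h_\pm|\le\Theta e^{C_1P}$ on that disc. Suppose that
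\[
\min(|h_+|,|h_-|)\le\Theta\quad\text{at }\lambda=re^{i\theta}\quad\text{whenever}\quad\frac1P\le r\le1,\quad|\sin\theta|\ge\frac1{\log P}.
\]
Then for at least one of the two signs, $|h_\pm|\le C_2\Theta$ on the disc $|\lambda|\le2/P$. Here $C_2$ depends only on $C_1$.
\end{lemma}

\begin{proof}
The functions $v_\pm=\log^+(|h_\pm|/\Theta)$ are continuous and subharmonic, and $v_\pm\le C_1P$. Put $\kappa=1/\log P\le\frac14$, and let $4/P\le r\le\frac12$. We may assume $\theta_\pm(r)>0$, since otherwise the maximum principle finishes the proof.

On the circle of radius $r$, the sets $\{v_+>0\}$ and $\{v_->0\}$ overlap in angular measure at most $2\pi\kappa$. If neither set is the whole circle, then
\[
\alpha_+(r)+\alpha_-(r)\ge\frac{4\pi}{\theta_+(r)+\theta_-(r)}\ge2(1-\kappa).
\]
If one of them is the whole circle, then for the other $\alpha(r)\ge1/(2\kappa)\ge2$, and the same lower bound holds. Hence for one of the two signs,
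\[
\int_{4/P}^{1/2}\alpha_\pm(r)\,\frac{dr}r\ge(1-\kappa)\log\frac P8\ge\log P-1-\log8 .
\]
By \eqref{tsuji}, the corresponding $v_\pm$ is at most $8eCC_1$ on $|\lambda|\le2/P$.
\end{proof}

\subsection{The integral over the low energies}
We return to the standing assumptions and put
\[
P=\ell\Lambda^{m+1},\qquad\eta=1/P .
\]
The contour $\Gamma_0$ then consists of the two segments $[-\Lambda,\Lambda]\pm i\eta$ and the vertical segment that joins them at $\Lambda$. For $|\lambda|\le3\Lambda$ we have $|U_k|\lesssim\Lambda^{m+1}$, and therefore
\begin{equation}\label{crude}
|T(p,q)|\le e^{CP}.
\end{equation}
The next proposition is the heart of the paper. Its integrand can be exponentially large in $P$, but the integral is almost linear in $P$.

\begin{prop}\label{low}
Let $Q_\lambda$ be a complex quadratic form on $2\times2$ matrices whose coefficients are polynomials in $\lambda$, bounded by $1$ for $|\lambda|\le3\Lambda$. Then
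\[
\Bigl|\int_{\Gamma_0}Q_\lambda(\bG_+)\,d\lambda\Bigr|\lesssim\Lambda^3P\log^2P .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the Weyl matrices.} Let $\mathcal I=(-4\Lambda,4\Lambda)$, and let $\mu$ be the restriction of $\tr\rho_p+\tr\rho_q$ to $\mathcal I$. By Lemma \ref{wkb}(ii), $\M_p(i\Lambda)=O(\Lambda^{1/2})$. Taking imaginary parts in \eqref{herg} gives
\[
\int\frac{\Lambda\,d\tr\rho_p(s)}{\Lambda^2+s^2}\lesssim\Lambda^{1/2},
\]
and the same holds at $q$. Hence $\mu(\mathcal I)\lesssim\Lambda^{3/2}$. Using \eqref{herg} with $\lambda'=i\Lambda$, we also get
\begin{equation}\label{Mb}
|\M_p(\lambda)|+|\M_q(\lambda)|\lesssim n(\lambda):=\Lambda^{1/2}+\int\frac{d\mu(s)}{|\lambda-s|}\qquad(|\lambda|\le3\Lambda).
\end{equation}
By \eqref{three}, it follows that
\begin{equation}\label{prod}
|\bG_+|\,|\bG_-|\lesssim n(\lambda)^2 .
\end{equation}

\emph{Step 2: removing the singularities.} Write $T(\lambda)$ for $T(p,q)$. The function $\M_q(\lambda)-\int_{\mathcal I}d\rho_q(s)/(\lambda-s)$ is holomorphic in $|\lambda|<4\Lambda$, and $(T(\lambda)-T(s))/(\lambda-s)$ is entire in $\lambda$. So by \eqref{Gpm} the functions
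\[
H_\pm(\lambda)=\bG_\pm(\lambda)-\int_{\mathcal I}\frac{T(s)\,d\rho_q(s)}{\lambda-s}
\]
extend holomorphically to $|\lambda|<4\Lambda$. They satisfy $H_+-H_-=TJ$.

The same argument applied to $\M_p=T\M_qT^t$, followed by Stieltjes inversion, shows that $d\rho_p=T\,d\rho_q\,T^t$ on $\mathcal I$. Write $d\rho_q=\Sigma\,d\mu$ there, with $\Sigma\ge0$. Then $\tr\Sigma+\tr(T\Sigma T^t)=1$ almost everywhere with respect to $\mu$. Hence
\[
|T\Sigma|\le|T\Sigma^{1/2}|\,|\Sigma^{1/2}|\le1 .
\]
So although $T$ may be huge, we have
\begin{equation}\label{GH}
|\bG_\pm-H_\pm|\le n(\lambda).
\end{equation}

\emph{Step 3: the dichotomy.} For $c\in[-\Lambda,\Lambda]$ put
\[
n_c=\Lambda^{1/2}+\int\frac{d\mu(s)}{\eta+|s-c|}.
\]
Let $\lambda=c+re^{i\theta}$ with $\eta\le r\le1$. For real $s$ we have $|\lambda-s|\ge|\sin\theta|\max(r,|s-c|)$. So $n(\lambda)\le2n_c\log P$ when $|\sin\theta|\ge1/\log P$. At such points \eqref{prod} and \eqref{GH} give
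\[
\min(|H_+|,|H_-|)\lesssim n_c\log P .
\]

On the circle $|\lambda-c|=2$, the bounds \eqref{crude}, \eqref{Mb} and \eqref{GH} give $|H_\pm|\le e^{CP}/|\im\lambda|$. The polynomial $(\lambda-c)^2-4$ has modulus $4|\im\lambda|$ on that circle. Multiplying by it and using the maximum principle, we get $|H_\pm|\le e^{C'P}$ for $|\lambda-c|\le1$.

Lemma \ref{dich} now provides a sign $\sigma(c)$ such that
\begin{equation}\label{sign}
|H_{\sigma(c)}(\lambda)|\lesssim n_c\log P\qquad(|\lambda-c|\le2\eta).
\end{equation}

\emph{Step 4: summation.} Choose points $-\Lambda=c_0<c_1<\dots<c_\nu=\Lambda$ with gaps between $\eta/2$ and $\eta$. Let $\gamma_i$ consist of the two horizontal pieces of $\Gamma_0$ over $[c_{i-1},c_i]$, together with the vertical piece if $i=\nu$. Then $\gamma_i$ lies in the disc $|\lambda-c_i|\le2\eta$, and $n(\lambda)\lesssim n_{c_i}$ on it. For the vertical piece this uses that $\mu$ is carried by $s\le\Lambda/2$.

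If $\sigma(c_i)=+$, then \eqref{GH} and \eqref{sign} give $Q_\lambda(\bG_+)=O(n_{c_i}^2\log^2P)$ on $\gamma_i$.

If $\sigma(c_i)=-$, they give $\bG_-=O(n_{c_i}\log P)$ on $\gamma_i$. Denote the polarization of $Q_\lambda$ by the same letter. By \eqref{three} and \eqref{prod},
\[
Q_\lambda(\bG_+)=Q_\lambda(TJ)+2Q_\lambda(\bG_+,\bG_-)-Q_\lambda(\bG_-)=Q_\lambda(TJ)+O(n_{c_i}^2\log^2P).
\]

It remains to integrate the entire function $Q_\lambda(TJ)$ over the $\gamma_i$ with $\sigma(c_i)=-$. Group these indices into maximal runs of consecutive integers. By Cauchy's theorem, each run contributes only integrals over the vertical segments $c_i+i[-\eta,\eta]$ at its two ends. There is no such segment at $c_\nu$, since the contour is already closed there.

At an end $c_i$ with $0<i<\nu$, the signs $\sigma(c_i)$ and $\sigma(c_{i+1})$ differ, and the segment lies in both of the corresponding discs. So \eqref{sign} bounds both $H_+$ and $H_-$ on it, and
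\[
|TJ|=|H_+-H_-|\lesssim(n_{c_i}+n_{c_{i+1}})\log P .
\]
At the end $c_0$ we have $|T|\lesssim\Lambda^{1/2}\le n_{c_1}$ by Lemma \ref{wkb}(iii).

Altogether the integral is $O\bigl(\log^2P\sum_i\eta\,n_{c_i}^2\bigr)$. For every $s$ we have $\sum_i\eta\,(\eta+|s-c_i|)^{-2}\lesssim1/\eta$. So Minkowski's inequality gives
\[
\sum_i\eta\,n_{c_i}^2\lesssim\Lambda^2+\mu(\mathcal I)^2/\eta\lesssim\Lambda^3P .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Put $w_n=\chi_n(\wt f-f)$, with $\chi_n$ as in Section \ref{s4}. All functions $f+\sum_n\theta_nw_n$ with $0\le\theta_n\le1$ lie in one bounded set $\B'$. We pass from $f$ to $\wt f$ by adding the $w_n$ one at a time. By Remark \ref{cont}, the corresponding solutions converge to $\wt u$. So it suffices to estimate a single step.

Let $u_\theta$, $0\le\theta\le1$, be the solutions with initial values $f_0+\theta w_n\in\B'$. Fix $p=(x,\bt)$ and $0<\delta_1<1$. Put $d=|x-n|$ and $D=D_0\jt^{1+\delta_1}$, with $D_0$ a large constant. We claim that for some $M$,
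\begin{equation}\label{step}
|\p_x^j(u_1-u_0)(p)|\lesssim\|w_n\|_{M,1}\times
\begin{cases}D^{1+(j+m+6)\delta_1}&\text{if }d\le D,\\ d^{-N}&\text{if }d>D.\end{cases}
\end{equation}
For $\delta_1$ small enough in terms of $\delta,j,m$, summing \eqref{step} over $n$ gives \eqref{main}. Taking $N=2$ in \eqref{main} gives \eqref{sup}.

\emph{The case $d>D$.} Take $\Lambda=d^{\,\delta_1/(4m)}$ and $\ell=3d$. Since $\jt\le d$, Theorem \ref{thm1} shows that the standing assumptions hold for all times of modulus at most $|\bt|$, with $\gamma$ and the $A_i$ depending only on $\B'$, $m$ and $\delta_1$. Moreover,
\[
\jt\Lambda^m\le d^{\,1/(1+\delta_1)+\delta_1/4},
\]
and this exponent is less than $1$. So Proposition \ref{local} applies when $D_0$ is large, and it gives \eqref{step}.

\emph{The case $d\le D$.} Take $\ell=3D$ and $\Lambda=\ell^{\delta_1}$. By Theorem \ref{thm1} the standing assumptions again hold, for all the $u_\theta$. Apply Theorem \ref{thm3} to $u_\theta$ and $u_{\theta'}$, divide by $\theta'-\theta$, and let $\theta'\to\theta$.

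The transfer matrices converge by Remark \ref{cont}. The Weyl matrices on the initial line converge because the perturbation has compact support. So by \eqref{Gpm} the integrands converge, uniformly on compact parts of $\Gamma$. On the tails they are dominated by Lemma \ref{decay}. Hence $\p_x^ju_\theta(p)$ is differentiable in $\theta$, and
\[
\p_\theta\p_x^ju_\theta(p)=-\frac1{\pi i}\int_\Gamma\int w_n(y)\,\p_x^{j+1}\bigl(G_\theta(p,y;\lambda)^2\bigr)\,dy\,d\lambda .
\]
By Lemma \ref{decay}, the tails contribute $O(\|w_n\|_{M,1})$ if $M\ge j+4$.

On $\Gamma_0$ we use $\p_x^2G=(\lambda-2u)G$ to write $\p_x^{j+1}(G^2)$ as a quadratic form in $G$ and $\p_xG$. Its coefficients are polynomials in $\lambda$, of size $O(\Lambda^{j+1})$ for $|\lambda|\le3\Lambda$. Apply Proposition \ref{low} with $q=(y,\mathbf 0)$, for each $y$ in the support of $w_n$. The contribution of $\Gamma_0$ is then at most a constant times
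\[
\|w_n\|_{0,1}\,\Lambda^{j+4}P\log^2P\lesssim\|w_n\|_{0,1}\,\ell\,\Lambda^{j+m+6}.
\]
The mean value theorem now gives \eqref{step}, and the theorem is proved. \qed

\section{Applications and further remarks}\label{s6}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
The expression $\p_n\Omega_{k,l}$ is symmetric in $k,l,n$. By Theorem \ref{thm1}, each $\Omega_{k,l}$ is a smooth function on $\RR^{m+1}$. So $(\Omega_{k,l})$ is the Hessian of a smooth function $\log\tau$. At $\bt=\mathbf 0$, the derivatives of $\log\tau$ of order at least two are the same differential polynomials in $f$ as in the formal theory.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The translates of $f$ form a bounded set. So \eqref{sup} and interpolation between $C^0$ and $C^{2M}$ give
\[
\|u(\cdot+h,\bt)-u(\cdot+h',\bt)\|_\infty\le C\jt^3\,\|f(\cdot+h)-f(\cdot+h')\|_\infty^{1/2}.
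\]
Thus, whenever a sequence of translates of $f$ converges uniformly, so does the corresponding sequence of translates of $u(\cdot,\bt)$. By Bochner's criterion, $u(\cdot,\bt)$ is almost periodic, and its frequency module is contained in that of $f$. Running the flow backwards gives the opposite inclusion.

For the second statement, let $U(\vartheta,\bt)$ be the value at $(0,\bt)$ of the solution with initial value $F(\vartheta+\alpha x)$. It is Lipschitz in $\vartheta$ by \eqref{sup}. Uniqueness gives $u(x,\bt)=U(\alpha x,\bt)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
We have $v(x,t)=u(x/\varepsilon,t/\varepsilon)$, where $u$ is the KdV solution with initial value $f(\varepsilon x)$. For $\varepsilon\le1$ this rescaling of the data does not increase any $C^M$ norm. So \eqref{sup} applies with constants independent of $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor4}]
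Let $\varphi_t$ be the KdV flow on $C_b^\infty$; it is a group by uniqueness. Consider the path $s\mapsto\varphi_{t-s}v(s)$, which joins $u(t)$ to $v(t)$. For $|h|\le1$ the functions $\varphi_hv(s)$ stay in a bounded set, by Theorem \ref{thm1}. Also $v(s+h)-\varphi_hv(s)=hF(s)+o(h)$ in $C^M$. So \eqref{sup} gives
\[
\bigl\|\p_x^j\bigl(\varphi_{t-s-h}v(s+h)-\varphi_{t-s}v(s)\bigr)\bigr\|_\infty\le C(1+t)^{2+\delta}\bigl(|h|\,\|F(s)\|_{C^M}+o(h)\bigr).
\]
Integrating this bound on the Dini derivative over $0\le s\le t$ proves the corollary.
\end{proof}

\subsection{Further remarks}

\begin{remark}
Reality of the data is used throughout, in the Weyl theory and in the positivity of the measures $\rho_p$. Boundedness is also needed, so the theorems do not cover the Witten--Kontsevich and Br\'ezin--Gross--Witten data $x$ and $C/(x-1)^2$ of \cite{DYZ}. They do cover finite sums of real non-singular Lam\'e potentials with incommensurable periods.
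\end{remark}

\begin{remark}
Some loss of derivatives in \eqref{sup} is unavoidable, because already the Airy group is unbounded on $C^j$. We have not tried to minimize $M$. We do not know whether the exponent $2$ in \eqref{sup} is optimal. Finally, Corollary \ref{cor2} concerns almost periodicity in $x$. It makes no assertion about almost periodicity in time, which is the subject of the conjecture in \cite{Dei}.
\end{remark}

\end{document}
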